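\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[mathscr]{euscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\claim}[2]{\begin{equation}\label{#1}\parbox{0.85\textwidth}{\itshape #2}\end{equation}}
\newcommand{\kbar}{\bar{k}}
\newcommand{\Xbar}{\bar{X}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\sE}{{\mathscr E}}
\newcommand{\sF}{{\mathscr F}}
\newcommand{\sL}{{\mathscr L}}
\newcommand{\sM}{{\mathscr M}}
\newcommand{\sN}{{\mathscr N}}
\newcommand{\sO}{{\mathscr O}}
\newcommand{\sQ}{{\mathscr Q}}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Pic}{{\rm Pic}}

\begin{document}
\title[Fano threefolds]{Rational points on Fano threefolds over $C_1$ fields}
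\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We prove that every smooth Fano threefold over a $C_1$ field of characteristic zero has a rational point. The conjecture of Lang, Manin and Koll\'ar (see \cite{Es}) predicts this for all smooth proper rationally connected varieties, and is known in dimension at most two (\cite{CT}). In dimension three the closest result is Pieropan's (\cite{Pi}, Theorem 1.8). It assumes that the field has normic forms of every degree, and it leaves open the prime Fano threefolds of genus $6,7,8,9$ and $10$. We settle these five genera, allowing singularities, and we need no assumption on normic forms.\\ \ \\

Throughout, $k$ is a field of characteristic zero which is $C_1$: a form of degree $d$ in more than $d$ variables has a nontrivial zero. A bar denotes extension of scalars to an algebraic closure $\kbar$. The finite extensions of $k$ have trivial Brauer group, so Galois invariant classes of line bundles on projective varieties descend. We use the following known facts.
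\begin{itemize}
\item[(i)] Any $r$ forms of the \emph{same} degree $d$ in more than $rd$ variables have a nontrivial common zero (\cite{La}, \cite{Na}).
\item[(ii)] $H^1(k,G)$ is trivial for every connected linear group $G$ (\cite{St}, Theorem 1.9).
\item[(iii)] A smooth proper geometrically rational curve or surface has a $k$-point (\cite{CT}).
\end{itemize}
A system of forms is anisotropic if it has only the trivial zero. If $k$ has an extension of degree $\ell$, repeated substitution of the norm form in itself gives anisotropic forms $N_{\ell^a}$ of degree $\ell^a$ in $\ell^a$ variables, for $a\ge 0$. Projective spaces are spaces of lines, and $\sQ$ denotes the tautological quotient bundle.

For $g=7,8,9,10$, let $\Sigma_g\subset\PP(V)$ be the following split homogeneous variety, in its minimal embedding.
$$
\begin{array}{c|l|c|c}
g&\Sigma_g&\text{type}&\dim\Sigma_g\\ \hline
7&\text{spinor variety }{\rm OG}_+(5,10)\subset\PP^{15}&D_5/P_5&10\\
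8&\text{Grassmannian }{\rm Gr}(2,6)\subset\PP^{14}&A_5/P_2&8\\
9&\text{Lagrangian Grassmannian }{\rm LG}(3,6)\subset\PP^{13}&C_3/P_3&6\\
10&\text{adjoint variety of }G_2\text{ in }\PP^{13}&G_2/P_2&5
\end{array}
$$
It is arithmetically Cohen-Macaulay, its ideal is generated by quadrics, and its canonical bundle is $\sO(2-\dim\Sigma_g)$. Its automorphism group is the connected adjoint group (\cite{De}).

\begin{defn}\label{defn:mukai}
A projective $k$-scheme $X$ of dimension $3$ is a \emph{Mukai threefold} of genus $g\in\{7,8,9,10\}$ if $\Xbar$ is isomorphic to a linear section of $\bar\Sigma_g$ by $\dim\Sigma_g-3$ hyperplanes. It is a Mukai threefold of genus $6$ if $\Xbar$ is integral, normal, and isomorphic to
\begin{equation}\label{eq:gm}
\{[w]\in\PP(W):\ \mu(w)\wedge\mu(w)=0,\ q(w)=0\},
\end{equation}
where $\dim W=8$, $\dim E=5$, the map $\mu:W\to\Lambda^2E$ is linear, and $q$ is a quadratic form.
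\end{defn}

By the theorem of Gushel and Mukai (\cite{Mu1}; see \cite{BKM} for a complete proof), a smooth Fano threefold of geometric Picard number $1$, index $1$ and genus $6\le g\le10$ is a Mukai threefold.

\begin{thm}\label{thm:mukai}
Every Mukai threefold $X$ over $k$ has a $k$-point.
\end{thm}

\begin{proof}
We first prove three statements on forms. We then descend the equations of $X$ to $k$. Finally we look for a point of $X$ on a family of linear spaces or of quadrics in the ambient variety.

The first two statements rest on Lang's method of substituting norm forms (\cite{La}). In each of them, a counterexample would itself provide the norm form one needs.

\claim{c:square}{A form $f$ of degree $2e$ in $n>e\ge1$ variables takes a square value, possibly $0$, at some nonzero vector.}

Suppose not. Then $k$ has a quadratic extension, and $f(x)-w^2$ has only the trivial zero. Put $f_0=z^e$ and
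$$
f_{a+1}=f\big(N_{2^a}(y_1),\ldots,N_{2^a}(y_n)\big)-f_a^2,
$$
the $y_i$ being new blocks of variables. The form $f_a$ is anisotropic, of degree $2^ae$, in $1+n(2^a-1)$ variables. This is impossible for $a$ large.

\claim{c:23}{A quadratic form $q$ and a cubic form $f$ in $6$ or more variables have a nontrivial common zero.}

We may assume there are $6$ variables. Suppose that $(q,f)$ is anisotropic. As $k$ is $C_1$, the form $q$ vanishes on a subspace of dimension $2$. On this subspace $f$ is irreducible, so $k$ has a cubic extension. Cut $648$ variables into blocks of six and apply $q$ and $f$ to each block. This gives $108$ quadrics and $108$ cubics. Treating the cubics in the same way, we replace them by $18$ forms of degree $6$ and $18$ of degree $9$. We then replace the latter by $3$ forms of degree $18$ and $3$ of degree $27$. The resulting system is anisotropic. It stays so when we group the quadrics by $N_{27}$, the sextics by $N_9$ and the forms of degree $18$ by $N_3$, and square the forms of degree $27$. We obtain $4+2+1+3=10$ forms of degree $54$ in $648>540$ variables, contradicting (i).

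For the third statement, let $U\subset\PP^{n-1}$ be an open subset whose complement has codimension $\ge2$ and no $k$-point. Let $\sE$, $\sF$, $\sL$ be vector bundles on $U$ of ranks $c+2$, $c$, $1$. Let $\lambda:\sE\to\sF$ be linear and $q$ be a quadratic form on $\sE$ with values in $\sL$. Put $\sM=\det\sE^\vee\otimes\det\sF\otimes\sL$.

\claim{c:disc}{If $\sM\simeq\sO(e)$ with $0<e<n$, there are $u\in U(k)$ and a nonzero vector $t$ in the fiber $\sE(u)$ with $\lambda(t)=0$ and $q(t)=0$.}

Indeed, let $b(x,y)=q(x+y)-q(x)-q(y)$. The determinant of
$$
\begin{pmatrix}b&\lambda^\vee\\ \lambda&0\end{pmatrix}:\
\sE\oplus(\sF^\vee\otimes\sL)\longrightarrow(\sE^\vee\otimes\sL)\oplus\sF,
$$
multiplied by $(-1)^{c+1}$, is a section $\delta$ of $\sM^{\otimes2}$. It is given by a form of degree $2e$. By \eqref{c:square}, there is $u\in U(k)$ at which $\delta$ is the square of an element of $\sM(u)$. If $\lambda(u)$ is not surjective, its kernel has dimension $\ge3$, and $q$ is isotropic on it. If $\lambda(u)$ is surjective, choose bases in which its matrix is $(0\,|\,1_c)$, and let $a_0x^2+a_1xy+a_2y^2$ be the restriction of $q$ to the kernel. Then $\delta(u)=a_1^2-4a_0a_2$ is a square, and $q$ is again isotropic on the kernel.

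We come to the descent. In genus $6$, the variety $X$ is of the shape \eqref{eq:gm} over $k$. This is \cite{DK}, Corollary 2.4, applied to a model of $(X,-K_X)$ over a finitely generated subfield of $k$. For $7\le g\le10$, put $\Sigma=\Sigma_g$, $n=\dim\Sigma$ and $c=n-3$.

\claim{c:desc}{$X$ is isomorphic over $k$ to a linear section of $\Sigma$ by $c$ hyperplanes.}

The point is that isomorphisms between linear sections extend to $\Sigma$. For smooth sections see \cite{DM}. We give a proof which allows singularities, along the lines of the theory of extensions in \cite{Wa}.

Let $T$ and $\sN$ be the tangent and normal bundles of $\Sigma$. We first check that $T(-1)$ and $T(-2)$ have no cohomology, and that $H^2(\Sigma,\Omega^1(1))=0$. We use Bott's theorem (\cite{Bo}). Let $\alpha$ be the simple root defining $\Sigma$, $\omega$ its fundamental weight, $\theta$ the highest root, and $\rho$ the sum of the fundamental weights.

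For $g=7,8,9$, the bundles $T$ and $\Omega^1$ are irreducible, of highest weights $\theta$ and $-\alpha$. The root $\theta$ is orthogonal to $\alpha$ and to a neighbor $\beta$ of $\alpha$ in the Dynkin diagram, namely $\beta=\alpha_3,\alpha_3,\alpha_2$ respectively. Hence $\theta-\omega+\rho$ and $-\alpha+\omega+\rho$ vanish on $\alpha^\vee$, while $\theta-2\omega+\rho$ vanishes on the coroot $\alpha^\vee+\beta^\vee$. So the three bundles have no cohomology.

For $g=10$ one has the contact sequence $0\to D\to T\to\sO(1)\to0$. Here $D\simeq D^\vee(1)$ is irreducible of highest weight $3\omega_1-\omega_2$. The weight $4\omega_1-j\omega_2$ is singular for $j=0,2$, and for $j=1$ a simple reflection takes it to $\rho$. Thus $D$ and $D(-2)$ have no cohomology, which settles $\Omega^1(1)$ and $T(-2)$. The cohomology of $D(-1)$ is one-dimensional, in degree $1$, so it remains to see that $H^0(T(-1))=0$. As $h^0(T)=h^0(\sO(1))$, all vector fields would be multiples of a nonzero section of $T(-1)$. This is absurd, since they generate $T$.

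It follows that
\begin{equation}\label{eq:van}
H^m(\Sigma,T(-j))=0\qquad\text{for }1\le m\le n-2,\quad j\in\{m,m+1\}.
\end{equation}
We have just seen the case $m=1$. For $m\ge2$, write $T(-j)=\Omega^{n-1}(n-2-j)$. If $j<n-2$, Akizuki-Nakano vanishing applies. If $j=n-2$, one uses that $h^{p,q}(\Sigma)=0$ for $p\ne q$. If $j=n-1$, then $m=n-2$ and the group is dual to $H^2(\Omega^1(1))$.

The kernel of $V\otimes\sO\to\sN(-1)$ is an extension of $T(-1)$ by $\sO(-1)$, and the $\sO(j)$ have no intermediate cohomology. By \eqref{eq:van} we obtain $H^0(\sN(-1))=V$, $H^i(\sN(-1-i))=0$ for $1\le i\le c$, and $H^i(\sN(-2-i))=0$ for $0\le i\le c$. For any three-dimensional section $Z$ of $\bar\Sigma$ by $c$ hyperplanes, the Koszul complex then gives
\begin{equation}\label{eq:normal}
H^0(Z,\sN(-1)|_Z)=\bar V,\qquad H^0(Z,\sN(-2)|_Z)=0.
\end{equation}

By adjunction, $\omega_X^{-1}$ embeds $X$ over $k$ in $\PP(W)$, where $W=H^0(X,\omega_X^{-1})^\vee$. Call a linear injection $i:\bar W\to\bar V$ admissible if $i^{-1}(\bar\Sigma)=\Xbar$ as schemes. By hypothesis there is one. Let $G\subset{\rm GL}(V)$ be the stabilizer of $\Sigma$, a connected group. We show that for $i,i'$ admissible there is a unique $h\in G(\kbar)$ with $hi=i'$.

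Let $B=S/I$ be the homogeneous coordinate ring of $\Xbar$, with $S={\rm Sym}\,\bar W^\vee$. Choose a complement to $i(\bar W)$ and write the coordinate ring of $\bar\Sigma$ as $S[t_1,\ldots,t_c]/J$. This ring is Cohen-Macaulay, so the $t_a$ form a regular sequence in it, the quotient is $B$, and $I=J/(t)J$. In particular each $q\in I_2$ lifts uniquely to $\tilde q\in J_2$, relations between these quadrics lift as well, and the normal bundle of $\Xbar$ is the restriction of $\sN$. So \eqref{eq:normal} says that $\Hom_S(I,B)_{-2}=0$ and that
$$
\kappa_i:\bar V\to\Hom_S(I,B)_{-1},\qquad v\mapsto\big(q\mapsto i^*(\partial_v\tilde q)\big)
$$
is an isomorphism. An element $h$ as required satisfies $\kappa_{i'}h=\kappa_i$, whence uniqueness.

Conversely, put $h=\kappa_{i'}^{-1}\kappa_i$. Since $\kappa_i(iw)=\partial_w$ does not depend on $i$, we have $hi=i'$. Let $J'$ be the ideal of $h^{-1}(\bar\Sigma)$ and $\tilde q'\in J'_2$ the lifting of $q$. By construction, $\tilde q$ and $\tilde q'$ have the same first derivatives along $i(\bar W)$. Hence
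$$
\tilde q'-\tilde q=\sum_{a\le b}\varphi_{ab}(q)\,t_at_b,\qquad\varphi_{ab}(q)\in\kbar.
$$
Lift a relation $\sum r_jq_j=0$ in $S$ to a relation $\sum\tilde r_j\tilde q_j=0$. Then $\sum_{a\le b}t_at_b\sum_j\tilde r_j\varphi_{ab}(q_j)$ lies in $J'$. The $t_a$ form a regular sequence modulo $J'$ too, so $\sum_jr_j\varphi_{ab}(q_j)=0$ in $B$. Thus $\varphi_{ab}$ defines an element of $\Hom_S(I,B)_{-2}=0$. We conclude that $J'=J$, that is $h\in G(\kbar)$.

Fix an admissible $i$. For $\sigma\in{\rm Gal}(\kbar/k)$, write $\sigma(i)=h_\sigma i$. By uniqueness, $\sigma\mapsto h_\sigma^{-1}$ is a cocycle. By (ii), $h_\sigma^{-1}=b^{-1}\sigma(b)$ for some $b\in G(\kbar)$. Then $bi$ is admissible and defined over $k$, which proves \eqref{c:desc}.

We can now find the point. For $g\ge7$, let $A\subset V^\vee$ be the $c$-dimensional space of linear equations of $X$ in $\Sigma$. The families of linear spaces and quadrics used below are classical.

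\smallskip
\emph{Genus $6$.} In the notation of \eqref{eq:gm}, take $U=\PP(E)=\PP^4$, $\sE=W\otimes\sO$, $\sL=\sO$ and $\sF=\Lambda^2\sQ$, with $\lambda$ induced by $\mu$. Then $\sM=\sO(3)$ and $3<5$. By \eqref{c:disc}, there are $v\ne0$ and $w\ne0$ with $q(w)=0$ and $\mu(w)\in v\wedge E$. So $[w]\in X(k)$.

\smallskip
\emph{Genus $8$.} Here $V=\Lambda^2E$ with $\dim E=6$, and $\dim A=5$. The spaces $v\wedge E$ consist of decomposable vectors. They form the subbundle $\sQ(-1)$ of $V\otimes\sO$ on $\PP(E)$, of rank $5$ and determinant $\sO(-4)$. The determinant of $\sQ(-1)\to A^\vee\otimes\sO$ is a quartic in $6$ variables, the Palatini quartic. At a rational zero of it, a nonzero vector of the kernel gives a point of $X$.

\smallskip
\emph{Genus $9$.} Here $E$ is symplectic of dimension $6$, $V$ is the primitive part of $\Lambda^3E$, and $\dim A=3$. On $U=\PP(E)$, the spaces $v^\perp/v$ form a symplectic bundle $\mathscr H$ of rank $4$. Its determinant is trivial, as is that of the primitive part $\Lambda^2_0\mathscr H$, of rank $5$. The map $v\otimes\eta\mapsto v\wedge\eta$ makes $\sE=(\Lambda^2_0\mathscr H)(-1)$ a subbundle of $V\otimes\sO$. Put $q(v\otimes\eta)=v^{\otimes2}\otimes(\eta\wedge\eta)$, with values in $\sL=\sO(-2)$. If $\eta\ne0$ and $\eta\wedge\eta=0$, then $\eta$ represents a Lagrangian plane of $v^\perp/v$, so that $[v\wedge\eta]\in\Sigma$. With $\sF=A^\vee\otimes\sO$ we find $\sM=\sO(5-2)$. As $3<6$, \eqref{c:disc} applies.

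\smallskip
\emph{Genus $10$.} Here $\dim A=2$. The flag variety of $G_2$ is a $\PP^1$-bundle over the quadric $G_2/P_1\subset\PP^6$, and its fibers map to lines of $\Sigma$. It is $\PP(\sE)$ for a subbundle $\sE\subset V\otimes\sO$ of rank $2$, whose fiber at the base point has the weights $\omega_2$ and $\omega_2-\alpha_2$. Their sum is $3\omega_1$, so $\det\sE=\sO(-3)$. The determinant of $\sE\to A^\vee\otimes\sO$ is therefore the restriction of a cubic form to the quadric. By \eqref{c:23} it vanishes at a rational point, and we conclude as in genus $8$.

\smallskip
\emph{Genus $7$.} Let $E$ be the split quadratic space of dimension $10$, and $Q\subset\PP(E)$ its quadric. Then $V=S^+$ and $V^\vee=S^-$ are the half-spin representations, and $\dim A=7$. We recall some standard facts (see \cite{Mu2}, \cite{Ot}). For $v\in E$, the bilinear form $\langle s,v\cdot s'\rangle$ on $S^\pm$ is symmetric. The formula $(\gamma(s),v)=\langle s,v\cdot s\rangle$ defines quadratic maps $\gamma:S^\pm\to E$. The vector $\gamma(s)$ is isotropic and $\gamma(s)\cdot s=0$. A nonzero spinor $s$ has $\gamma(s)=0$ if and only if it is pure, that is, its annihilator in $E$ is totally isotropic of dimension $5$. In particular $\Sigma$ is defined by $\gamma=0$.

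For $[v]\in Q$, the kernel of $v$ on $S^+$ is $v\cdot S^-$. These kernels form the spinor bundle $\sS\subset S^+\otimes\sO_Q$, of rank $8$ and determinant $\sO(-4)$. If $v'\perp v$, then $vv'v=0$ in the Clifford algebra, so $\gamma(v\cdot S^-)\subset kv$. Thus $\gamma$ is a quadratic form on $\sS$ with values in $\sO(-1)$, and its nonzero isotropic vectors give points of $\Sigma$. By symmetry, if $s\in S^-$ satisfies $v\cdot s=0$, the linear form $s$ vanishes on the fiber of $\sS$ at $[v]$. There are two cases.

Assume first that $A$ contains a pure spinor $s$. Let $U\simeq\PP^4\subset Q$ be given by its annihilator. Take $\sE=\sS|_U$, $\sL=\sO(-1)$ and $\sF=(A/ks)^\vee\otimes\sO$. Then $\sM=\sO(4-1)$ and $3<5$.

Assume next that $\gamma$ has no nontrivial zero on the $k$-vector space $A$. Let $U\subset\PP(A)=\PP^6$ be the open set $\gamma\ne0$. Its complement has no $k$-point. It has codimension $\ge2$, since a common factor of the components of $\gamma|_A$ would be a form of degree $\le2$ in $7$ variables, hence would have a zero. We have a morphism $\gamma:U\to Q$. Take $\sE=\gamma^*\sS$, of determinant $\sO(-8)$, and $\sL=\sO(-2)$. Since $\gamma(s)\cdot s=0$, the map $\sE\to A^\vee\otimes\sO$ factors through $\sF=\sQ^\vee$, of rank $6$ and determinant $\sO(-1)$. Then $\sM=\sO(8-1-2)$ and $5<7$.

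In both cases \eqref{c:disc} gives a pure spinor in $S^+$ annihilated by $A$, that is a $k$-point of $X$.
\end{proof}

\begin{thm}\label{thm:fano}
Every smooth Fano threefold $X$ over $k$ has a $k$-point.
\end{thm}

\begin{proof}
We need two more statements.

\claim{c:24}{If $q$ is a quadratic and $f$ a quartic form in $5$ or more variables, there is $x\ne0$ such that $q(x)=0$ and $f(x)$ is a square.}

This is clear if all elements of $k$ are squares. Otherwise apply (i) to the three quartics $N_2(q(x),q(x'))$, $f(x)-N_2(y)^2$ and $f(x')-N_2(y')^2$, in at least $14$ variables. In a nontrivial zero, one of $x$, $x'$ is nonzero.

\claim{c:conic}{Let $\mathscr C\to B$ be a smooth proper family of curves of genus $0$ over a smooth geometrically rational surface, not necessarily proper. If there is a morphism $\mathscr C\to X$, then $X(k)\ne\emptyset$.}

By (iii), a smooth compactification of $B$ has a $k$-point. A general formal arc through it gives a point of $B$ over $k((t))$. The fiber is a conic, which over $k((\sqrt t))$ has a diagonal equation with coefficients in $k$, hence a point. So $X$ has a point over $k((\sqrt t))$, and we specialize it by properness.

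We argue by induction on the rank $m$ of $\Pic(\Xbar)$.

\smallskip
\emph{Assume that $\Pic(X)$ has rank $\ge2$.} We adapt to $k$ the analysis of extremal rays in \cite{MM}. Call a prime divisor $D\subset\Xbar$ negative if it is isomorphic to $\PP^2$ or to an irreducible quadric, and $\sO(-D)|_D$ is ample. On these surfaces effective Cartier divisors are nef. Hence two distinct negative divisors $D,D'$ are disjoint: a curve in $D\cap D'$ would have both negative and nonnegative intersection with $D$. By \cite{Mo}, Theorem 3.3, a birational extremal contraction of $\Xbar$ either contracts a negative divisor, or is the blow-up of a smooth curve in a smooth threefold.

The cone of curves of $X$ is polyhedral. We choose an extremal ray $R$ of it as follows. If there is a negative divisor, let $\Delta$ be the sum of its conjugates, and take $R$ with $\Delta\cdot R>0$. Otherwise $R$ is arbitrary. Let $\varphi:X\to Y$ be the contraction of $R$, defined over $k$. We have $\dim Y>0$. If $\dim Y=1$, then $Y\simeq\PP^1$, a general rational fiber is a del Pezzo surface, and (iii) applies. If $\dim Y=2$, then $\bar Y$ is rationally connected, hence rational, and \eqref{c:conic} applies.

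Suppose that $\varphi$ is birational, and let $\Phi$ be the face of the cone of curves of $\Xbar$ which it contracts. Let $E_1$ be the exceptional divisor of a ray of $\Phi$, and $E=\sum E_i$ the sum of its distinct conjugates. By the negativity lemma, $E\cdot R<0$. So $E$ is negative on every contracted curve, and the exceptional divisor of any ray of $\Phi$ is one of the $E_i$. No $E_i$ is a negative divisor, for $\Delta$ would then be nonpositive on the curves of $E_i$. So every ray of $\Phi$ is spanned by the fiber of a $\PP^1$-bundle structure on some $E_i$, on which $E_i$ has degree $-1$. Two rays cannot share $E_i$, which would then be $\PP^1\times\PP^1$ and negative.

Let $\ell_i$ be the fiber in $E_i$. From $E\cdot\ell_i<0$ we get $E_j\cdot\ell_i=0$ for $j\ne i$. A component of $E_i\cap E_j$ would thus be a fiber in both surfaces, on which $E_j$ would have degree $0$ and $-1$. So the $E_i$ are disjoint. A contracted curve $\Gamma\subset E_i$ has class $\sum a_j\ell_j$ with $a_j=-E_j\cdot\Gamma=0$ for $j\ne i$, hence is a fiber. It follows that $Y$ is smooth and that $\bar\varphi$ is the blow-up of disjoint smooth curves $C_i$.

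We check that $Y$ is Fano. The cone of curves of $\bar Y$ is spanned by finitely many curves, and $-K_Y$ is positive on every curve other than the $C_i$. Suppose that $-K_Y\cdot C_i\le0$. As
$$
0<K_X^2\cdot E_i=-K_Y\cdot C_i+2-2g(C_i),
$$
the curve $C_i$ is rational. Its normal bundle is $\sO(a)\oplus\sO(b)$, with $a\ge b$ and $a+b+2=-K_Y\cdot C_i\le0$. On the section of $E_i$ defined by $\sO(a)$, the divisor $-K_X$ has degree $b+2>0$. So $a=b=-1$ and $E_i$ is negative, a contradiction. By induction $Y$ has a $k$-point. The fiber of $\varphi$ over it is a point or a projective line, so $X(k)\ne\emptyset$.

\smallskip
\emph{Assume that $\Xbar$ has index $\ge2$.} As $\Pic(\Xbar)$ is torsion free, the fundamental divisor class is Galois invariant, hence defined over $k$. A general member of its linear system is a smooth del Pezzo surface (\cite{IP}, Chapter 2). Since $k$ is infinite, (iii) applies.

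\smallskip
\emph{Assume that $m=1$ and that the index is $1$.} The genus $g$ satisfies $2\le g\le12$ and $g\ne11$. For $g\le5$ the anticanonical morphism, which is defined over $k$, gives the following descriptions (\cite{IP}, Chapter 4).
\begin{itemize}
\item If $g=2$, then $X$ is a double cover $w^2=f(x)$ of $\PP^3$, with $f$ a sextic. We apply \eqref{c:square}.
\item If $g=3$, then $X$ is a quartic in $\PP^4$, or a double cover $w^2=f(x)$ of a quadric in $\PP^4$, with $f$ a quartic. We apply the $C_1$ property or \eqref{c:24}.
\item If $g=4$, then $X$ is the intersection of a quadric and a cubic in $\PP^5$. We apply \eqref{c:23}.
\item If $g=5$, then $X$ is the intersection of three quadrics in $\PP^6$. We apply (i).
\end{itemize}
The cases $6\le g\le10$ follow from Theorem \ref{thm:mukai}. If $g=12$, the Hilbert scheme of conics of $\Xbar$ is $\PP^2$ (\cite{KPS}, Theorem 1.1.1). By (iii), $X$ contains a plane conic defined over $k$, and this conic has a $k$-point.

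\smallskip
\emph{Assume finally that $\Pic(X)$ has rank $1$, that $m\ge2$, and that the index is $1$.} By \cite{Pr}, Theorem 1.2, $\Xbar$ is one of the following:
\begin{itemize}
\item[(a)] a divisor of type $(2,2)$ in $(\PP^2)^2$;
\item[(b)] an intersection of three divisors of type $(1,1)$ in $(\PP^3)^2$;
\item[(c)] an intersection of divisors of types $(1,1,0)$, $(1,0,1)$, $(0,1,1)$ in $(\PP^2)^3$;
\item[(d)] a divisor of type $(1,1,1,1)$ in $(\PP^1)^4$;
\item[(e)] a double cover of $(\PP^1)^3$, with branch divisor of type $(2,2,2)$;
\item[(f)] a double cover of a divisor of type $(1,1)$ in $(\PP^2)^2$, with branch divisor of type $(2,2)$;
\item[(g)] the blow-up of a smooth quadric along a rational normal quartic $\Gamma$.
\end{itemize}

In the cases (a) to (f) we have a finite morphism $\Xbar\to(\PP^s)^m$. Each projection to $\PP^s$ has connected fibers, and forgetting any one factor contracts a curve. So these $m$ projections are the contractions defined by the extremal rays of the nef cone. The Galois group permutes them, and does so transitively since $\Pic(X)$ has rank $1$. The first one is thus defined over a field $L$ of degree $m$ over $k$, with target $\PP(M)$ for an $L$-vector space $M$. We obtain a $k$-morphism from $X$ to the Weil restriction $P=R_{L/k}\PP(M)$.

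Regard $M$ as a $k$-vector space of dimension $m(s+1)$. As $L$ is a field, every nonzero vector of $M$ gives a $k$-point of $P$. The multihomogeneous equations of the image of $\Xbar$, of the types listed, span a Galois stable space of forms on $M\otimes_k\kbar$, which has a basis over $k$. In the cases (a) to (d) we have to solve, respectively, one quartic in $6$ variables, three quadrics in $8$ variables, three quadrics in $9$ variables, and one quartic in $8$ variables. This is possible by (i). In the cases (e) and (f), the double cover is given over $k$ by a section of the square of $\sO(1,\ldots,1)$, that is by $w^2=f(x)$ with $f$ a form of degree $2m$ on $M$. In both cases there are $6$ variables, and we apply \eqref{c:square} and \eqref{c:24} respectively.

In case (g), let $H$ be the pull-back of the hyperplane class and $E$ the exceptional divisor, so that $-K_X=3H-E$. Let $H'$ and $E'$ be their Galois conjugates. The class $H+H'$ is proportional to $K_X$. As $K_X^2\cdot H=14$ and $-K_X^3=28$, it is equal to $-K_X$. Consider the integral curves not contained in $E\cup E'$ on which $H$ and $H'$ both have degree $1$. They form a Galois stable set. They are strict transforms of lines of the quadric meeting $\Gamma$ once, and the general such line occurs. The lines through a point of the quadric form a smooth conic, so this family is birational to a conic bundle over $\Gamma$. Its closure in the Hilbert scheme is therefore a geometrically rational surface defined over $k$. We apply \eqref{c:conic} to an open subset of it.
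\end{proof}

Cutting by hyperplanes extends the result to higher dimension. For smooth varieties, this improves \cite{Pi}, Theorem 1.7, which requires index $>n-2$ and normic forms of every degree.

\begin{cor}\label{cor:index}
Every smooth Fano variety over $k$ of dimension $n$ and geometric index at least $n-2$ has a $k$-point.
\end{cor}

\begin{proof}
For $n\le3$, apply (iii) and Theorem \ref{thm:fano}. Let $n\ge4$. The fundamental linear system is defined over $k$. Its general member is smooth, by the theorems of Kobayashi-Ochiai and Fujita if the index is $\ge n-1$ (see \cite{IP}, Chapter 3), and by \cite{Me} if it is $n-2$. Such a member is a Fano variety of dimension $n-1$ and index $\ge n-3$. Since $k$ is infinite, we conclude by induction.
\end{proof}

\begin{rmk}
We do not obtain the conjecture for all rationally connected threefolds. By \cite{Pi}, Theorem 1.3, this would require all terminal $\mathbb Q$-factorial Fano threefolds of Picard number $1$ over $k$. Theorem \ref{thm:mukai} covers those which are Mukai threefolds, singular or not, but it says nothing on the non-Gorenstein ones.

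Nor can one weaken the hypothesis on $k$ in Theorem \ref{thm:fano} to cohomological dimension $\le1$, although this is all that the descent \eqref{c:desc} uses. By \cite{CTM}, there is a field of characteristic zero and cohomological dimension $1$ with a smooth cubic surface $S$ without rational points, and $S\times\PP^1$ is a smooth Fano threefold.
\end{rmk}

\end{document}
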